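\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\R}{\mathbb R}
\newcommand{\les}{\lesssim}
\newcommand{\ges}{\gtrsim}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cM}{\mathcal M}
\newcommand{\bM}{\mathbf M}
\newcommand{\bX}{\mathbf X}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Fractional Schr\"odinger equation]{Uniform Sobolev bounds and decay for the defocusing fractional Schr\"odinger equation on the real line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the defocusing cubic Schr\"odinger equation on the real line with dispersion $(-\Delta)^\alpha$, $\frac12<\alpha<1$. We prove that for each $s>\frac12$ the $H^s$ norm of every solution is bounded uniformly in time. The data may be arbitrarily large, and no spatial localization is assumed. This removes the time growth from the polynomial bounds of Erdo\u{g}an, G\"urel and Tzirakis. We also show that every solution tends to zero in $L^\infty$, obeys a global $L^6$ estimate away from the zero frequency, and has a limiting distribution of mass in frequency. The proof combines a normal form transform with two interaction Morawetz estimates, one of which has a width adapted to the times at which the solution concentrates.
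\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the long time behavior of the defocusing equation
\begin{equation}\label{sch}
\left\{
\begin{array}{l}
iu_t=(-\Delta)^\alpha u+|u|^2u,\quad x\in\R,\quad t\in\R,\\
u(0,x)=u_0(x)\in H^s(\R),
\end{array}\right.
\end{equation}
with $\frac12<\alpha<1$. It arises in fractional quantum mechanics \cite{laskin} and as a continuum limit of lattice models with long range interactions \cite{kls}. Cho, Hwang, Kwon and Lee \cite{chkl} proved local wellposedness for $s\ge\frac{1-\alpha}2$; for the periodic theory see \cite{det,ms}. The mass and the energy
$$
M=\int|u|^2dx,\qquad E=\int\big||\nabla|^\alpha u\big|^2dx+\frac12\int|u|^4dx
$$
are conserved, so solutions are global for $s\ge\alpha$ and bounded in $H^\alpha$.

These laws do not prevent a transfer of energy to ever higher frequencies. Following Bourgain \cite{bou}, one measures such a transfer by the growth of the norms $H^s$, $s>\alpha$. Erdo\u{g}an, G\"urel and Tzirakis \cite{egt} proved that the nonlinear part of the solution gains almost $2\alpha-1$ derivatives, and deduced that
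\begin{equation}\label{egtbound}
\|u(t)\|_{H^s}\les\la t\ra^{\max(1,\frac{s-\alpha}{2\alpha-1}+)}.
\end{equation}
Polynomial bounds for related equations can be found in \cite{soh,thi,bptv,krs}. We know of no estimate for general solutions of \eqref{sch} that is better than polynomial.

The usual routes to a uniform bound are not available here. When $\alpha=1$ the equation is completely integrable and has a conserved quantity at each regularity \cite{kt,kvz}, but no such structure is known for $\alpha<1$. One cannot appeal to scattering, since the cubic term is long range in one dimension. Modified scattering is known for small and localized data, see Saut and Wang \cite{sw} and, for $\alpha=\frac14$, Ionescu and Pusateri \cite{ip}. The closest results to ours are those of Ifrim and Tataru \cite{it1,it4}. They obtain uniform Sobolev bounds and $L^6$ estimates without localization for a wide class of defocusing cubic equations with smooth convex dispersion relations, provided that the data are small. For large data the natural tool is the interaction Morawetz inequality \cite{ckstt,cgt,pv}, whose proof relies on the dispersion relation being quadratic. This obstruction is discussed in \cite{wang}, where uniform bounds below the energy space are proved for radial solutions in three dimensions.

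Our main result is that the Sobolev norms do not grow at all.

\begin{theorem}\label{thm:1}
Fix $\frac12<\alpha<1$ and $s>\frac12$. For every $u_0\in H^s(\R)$ the equation \eqref{sch} has a unique solution $u\in C(\R;H^s)$, and
$$
\sup_{t\in\R}\|u(t)\|_{H^s}\le C,
$$
where $C$ depends only on $\alpha$, $s$ and an upper bound for $\|u_0\|_{H^s}$.
\end{theorem}

The range $\frac12<s<\alpha$ includes data of infinite energy. The next theorem says that all these solutions disperse. Below, $u_N$ and $u_{\le N}$ are the usual Littlewood--Paley projections, $N$ is dyadic, and the constants have the same dependence as in Theorem~\ref{thm:1}.

\begin{theorem}\label{thm:2}
Under the assumptions of Theorem~\ref{thm:1} there is $p=p(\alpha,s)<\infty$ such that
$$
\int_\R\|u(t)\|_{L^\infty}^p\,dt\le C,\qquad \lim_{t\to\pm\infty}\|u(t)\|_{L^\infty}=0.
$$
Moreover $\|u-u_{\le N}\|_{L^6(\R\times\R)}\le C_N$ for every $N>0$.
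\end{theorem}

The last theorem gives a smoothing estimate for the dyadic masses which is uniform in time, and shows that the exchange of mass between frequencies comes to an end.

\begin{theorem}\label{thm:3}
Under the assumptions of Theorem~\ref{thm:1},
$$
\sum_{N\ge1}N^{2s+3\alpha-1}\sup_{t\in\R}\Big|\|u_N(t)\|_{L^2}^2-\|u_N(0)\|_{L^2}^2\Big|\le C.
$$
As $t\to\pm\infty$ the measures $\frac1{2\pi}|\widehat u(t,\xi)|^2d\xi$ converge weakly to measures $\nu_\pm$, and $\|u(t)\|_{H^s}^2\to\int\la\xi\ra^{2s}d\nu_\pm$. If $s\ge\alpha$, then $\int|\xi|^{2\alpha}d\nu_\pm=E$.
\end{theorem}

We do not prove modified scattering, nor the $L^6$ bound near the zero frequency. The defocusing sign and the fact that $x\in\R$ are both essential to the argument.

The proof has two parts. The first is a Morawetz estimate at a fixed dyadic frequency. Here we follow Ifrim and Tataru \cite{it1,it4}: we correct the mass and momentum densities by quartic terms, build the interaction functional from the corrected densities, and prove bounds that are uniform under translation of one factor. The corrections are a local version of the modified energies of \cite{ckstt2}, and they rest on the resonance identity of \cite{det}. We obtain positivity of the quartic term from a commutator inequality, and we show that every error term carries a spare factor of $\|u(t)\|_{L^\infty}$. For large data this factor is not small, and the estimate does not close.

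The second part, which is the main new ingredient, bounds the total time during which $\|u(t)\|_{L^\infty}>A$ by a power of $1/A$. An interaction functional of large width $\ell$ is monotone up to an error $O(\ell^{-2\alpha})$ per unit time. A concentration of $u$ produces a gain of only about $1/\ell$ per unit time. However, the local conservation laws force this gain to persist for a time comparable to $\ell$, so the total gain from one concentration does not depend on $\ell$. We let $\ell$ grow with the distance to the nearest concentration time. Since $2\alpha>1$, the error per concentration is then smaller than the gain, which bounds the number of concentrations. Averaging over windows appears in Dodson and Murphy \cite{dm}, time dependent widths in Nakanishi \cite{nak} and Dodson \cite{dod}, and the counting of concentrations by a Morawetz estimate in \cite{nak}. Together the two parts give a sublinear inequality between the space-time norms at neighboring frequencies, and we iterate it down to frequency zero.

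Section 2 contains the notation and two elementary lemmas. In Section 3 we apply the normal form transform and prove the frequency localized estimates. Section 4 is devoted to the decay estimate, and the three theorems are proved in Section 5.

\section{Notation and Preliminaries}

We write $\sigma=2\alpha\in(1,2)$, $a(\xi)=|\xi|^\sigma$, $D=-i\partial_x$, $\widehat f(\xi)=\int e^{-ix\xi}f\,dx$, and
$$
f[\xi,\eta]=\int_0^1f'(\eta+\tau(\xi-\eta))\,d\tau
$$
for the divided difference. The letters $N,L$ denote elements of $2^{\mathbb Z}$, and $\lambda(L)=\log(2+L)$. Fix a smooth even function $0\le\chi\le1$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Let $\psi=\chi-\chi(2\,\cdot)$, $u_N=\psi(D/N)u$ and $u_{\le N}=\chi(D/N)u$. For $\xi\in\R^k$ we put
$$
|\xi|=\max_j|\xi_j|,\qquad h=\xi_1-\xi_2+\xi_3-\cdots,\qquad \Psi_L(\xi)=\prod_j\chi(\xi_j/L)-\prod_j\chi(2\xi_j/L).
$$
Thus $\Psi_L$ is supported in $L/2\le|\xi|\le2L$. For even $k$ define
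$$
\Lambda_k(S)(x)=\frac1{(2\pi)^k}\int S(\xi)e^{ixh}\,\widehat u(\xi_1)\overline{\widehat u(\xi_2)}\cdots\widehat u(\xi_{k-1})\overline{\widehat u(\xi_k)}\,d\xi .
$$

Let $\cM$ be the Banach algebra of Fourier transforms of finite measures. Composition with an affine map does not increase the $\cM$ norm. If $S\in\cM$, then $\Lambda_k(S)$ is a superposition, of total weight $\|S\|_{\cM}$, of products of translates of $u$ and $\bar u$. We use Wiener's lemma in its local form: if $S$ is locally in $\cM$ and does not vanish on an open set, then $1/S$ is locally in $\cM$ there. Since $a'$ is homogeneous of degree $\sigma-1$, the inverse Fourier transform of $\omega a'$ is $O(\la z\ra^{-\sigma})$, uniformly for $\omega$ in bounded subsets of $C_c^\infty$. In particular $a$ and $a'$ are locally in $\cM$.

Data in $H^\infty$ give global solutions in $C^1(\R;H^\infty)$, because the mass and the energy control the $L^\infty$ norm. We work with such solutions until Section 5, and this justifies all the computations below. By \eqref{sch},
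\begin{equation}\label{dt}
\partial_t\Lambda_k(S)=-i\Lambda_k\big((a(\xi_1)-a(\xi_2)+\dots-a(\xi_k))S\big)-i\Lambda_{k+2}(S^+),
\end{equation}
where
$$
S^+=\sum_{j=1}^k(-1)^{j+1}S(\xi_1,\dots,\xi_{j-1},\xi_j-\xi_{j+1}+\xi_{j+2},\xi_{j+3},\dots,\xi_{k+2}).
$$
In particular, $\rho=|u|^2$ and $p=\operatorname{Re}(\bar uDu)$ satisfy
\begin{equation}\label{laws}
\rho_t+j_x=0,\qquad p_t+\big(T+\tfrac12\rho^2\big)_x=0,
\end{equation}
with $j=\Lambda_2(a[\xi_1,\xi_2])$ and $T=\Lambda_2(\frac{\xi_1+\xi_2}2a[\xi_1,\xi_2])$.

We need two kinds of weights. Fix $0<\gamma<\sigma-1$. Let $\varphi$ be the convolution of $\la z\ra^{-1-\gamma}$ with a nonzero, nonnegative, even Schwartz function with spectrum in $[-1,1]$. Then $\varphi\approx\la z\ra^{-1-\gamma}$ and $|\varphi'|\les\varphi$. Put $\varphi_R=R^{-1}\varphi(\cdot/R)$ and $\Phi_R(z)=\int_0^z\varphi_R$, a bounded function.

\begin{lemma}\label{lem:comm}
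Let $f$ be real, with $f'\ge c_0>0$ and $f'=1+\widehat\kappa$, where $|\kappa(z)|\le C_0\la z\ra^{-\sigma}$. For $R\ge R_0(c_0,C_0)$ and $F\in H^1$,
$$
\big\la i[f(D),\Phi_R]F,F\big\ra\ge\frac{c_0}2\int\varphi_R|F|^2dz.
$$
\end{lemma}
\begin{proof}
The commutator is the sum of $\varphi_R$ and the operator with kernel $\kappa(z-z')\Phi_R[z,z']$. Hence it equals $\sqrt{\varphi_R}\,(f'(D)+H)\sqrt{\varphi_R}$, where $H$ has the kernel $\kappa(z-z')e(z/R,z'/R)$ and
$$
e(z,z')=\frac{\Phi_1[z,z']}{\sqrt{\varphi(z)\varphi(z')}}-1.
$$
We claim that $|e|\les|z-z'|^\gamma$. Let $|z|\le|z'|$. If $|z-z'|\le1$, then $|e|\les|z-z'|$. If $1\le|z-z'|\le|z'|/2$, the values of $\varphi$ between $z$ and $z'$ are comparable, and $|e|\les1$. Otherwise $|z-z'|\approx\la z'\ra$, and the boundedness of $\Phi_1$ gives $|e|\les\la z'\ra^{-1}\la z'\ra^{1+\gamma}$. This proves the claim. By Schur's test, $\|H\|\les C_0R^{-\gamma}\int\la z\ra^{\gamma-\sigma}dz$, which is at most $c_0/2$ for large $R$.
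\end{proof}

Next fix a real even Schwartz function $\zeta$ with spectrum in $[-1,1]$ and $\zeta\ge1$ on $[-1,1]$. Given $\ell\ge1$ and $x\in\R$, let
$$
\zeta_x(y)=\zeta\Big(\frac{y-x}\ell\Big),\qquad d\nu_x=\frac1{2\pi}|\widehat{\zeta_xu}(\xi)|^2d\xi,
$$
$$
\mu_x=\int d\nu_x=\int\zeta_x^2\rho,\qquad P_x=\int\xi\,d\nu_x=\int\zeta_x^2p.
$$

\begin{lemma}\label{lem:window}
We have $\|\zeta_xu\|_{H^{1/2}}\les\|u\|_{H^{1/2}}$ and $\int\|\zeta_xu\|_{H^{1/2}}^2dx\les\ell\|u\|_{H^{1/2}}^2$. If $|d(\xi_1,\xi_2)-m(\xi)|\le\eps\la\xi\ra$ whenever $|\xi_1-\xi|,|\xi_2-\xi|\le1/\ell$, then
$$
\Big|\int\zeta_x^2\Lambda_2(d)\,dy-\int m\,d\nu_x\Big|\les\eps\|u\|_{H^{1/2}}^2.
$$
\end{lemma}
\begin{proof}
The function $\widehat{\zeta_x}$ is supported in $[-1/\ell,1/\ell]$ and has $L^1$ norm $O(1)$. The first bound follows from Young's inequality, and the second from Plancherel's theorem in $x$. The difference in the third equals
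$$
\frac1{(2\pi)^3}\iiint\big(d(\xi_1,\xi_2)-m(\xi)\big)\,\widehat{\zeta_x}(\xi-\xi_1)\widehat u(\xi_1)\,\overline{\widehat{\zeta_x}(\xi-\xi_2)\widehat u(\xi_2)}\,d\xi_1d\xi_2d\xi,
$$
and Young's inequality applies again.
\end{proof}

\section{Normal Form and Frequency Localized Estimates}

From now on $J$ is a compact time interval containing $0$. \emph{No constant will depend on $J$.} Fix $K=2^{14}$, $c=2^{-17}$ and $\delta=10^{-5}$. Define
$$
U=\sup_{t\in J}\|u(t)\|_{L^\infty},\qquad B(A)=\big|\{t\in J:\|u(t)\|_{L^\infty}>A\}\big|,\qquad M_N=\sup_{t\in J}\|u_N(t)\|_{L^2}^2,
$$
$$
X_N=\sup_{z\in\R}\int_J\Big(\big\|u_N(\cdot+z)\,u_{\le KN}^2\big\|_{L^2}^2+N^{\sigma-2}\big\|\partial_x\big(u_N(\cdot+z)\,\overline{u_{\le KN}}\big)\big\|_{L^2}^2\Big)dt,
$$
$$
\bM_N=\sum_{L\ge cN}\lambda(L/N)M_L,\qquad \bX_N=\sum_{L\ge cN}\lambda(L/N)X_L.
$$
Since $u$ is smooth and $J$ is compact, $M_N$ and $X_N$ decay rapidly as $N\to\infty$, and $\sum_{N\le1}X_N<\infty$. The scaling $u\mapsto N^{-\sigma/2}u(N^{-\sigma}t,N^{-1}x)$ preserves the equation and moves frequency $N$ to frequency $1$. It multiplies
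\begin{equation}\label{scaling}
\text{time by }N^\sigma,\quad U\text{ by }N^{-\sigma/2},\quad\text{masses by }N^{1-\sigma},\quad\text{the }X_L\text{ by }N^{1-2\sigma}.
\end{equation}

Let $\Gamma\subset\R^k$ be the set where all coordinates have the same sign and $\min_j|\xi_j|>\frac9{10}|\xi|$. It is the union of two open convex cones. We call a symbol $S$ \emph{admissible} if it is supported in $\{|\xi|\ge\frac1{20},\ |h|\le4\delta\}$ and $\|S\Psi_L\|_{\cM}\les\lambda(L)$ for all $L$. An admissible symbol on $\R^6$ is \emph{null} if it is smooth in $\Gamma$, vanishes on the diagonal $\xi_1=\dots=\xi_6$, and vanishes in $\Gamma$ for large $|\xi|$.

\begin{lemma}\label{lem:multi}
For $A>0$ let $\mathcal R(A)=A\bX_1+B(A)U^4\bM_1$.
\begin{itemize}
\item[(a)] If $S$ is admissible on $\R^k$, $k=4,6,8$, then $\|\Lambda_k(S)\|_{L^1_x}\les U^{k-2}\bM_1$ on $J$.
\item[(b)] If $S$ is null, then $\|\Lambda_6(S)\|_{L^1(J\times\R)}\les\mathcal R(A)$.
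\item[(c)] If $S$ is admissible on $\R^8$, then $\|\Lambda_8(S)\|_{L^1(J\times\R)}\les(U+U^2)\mathcal R(A)$.
\end{itemize}
The same bounds hold, uniformly, if the factors are replaced by arbitrary translates of $u$.
\end{lemma}
\begin{proof}
Write $S=\sum S\Psi_L$. Only $L\ge2^{-5}$ contribute, and $S\Psi_L$ is supported in $L\Sigma$, where $\Sigma=\{\frac12\le|\xi|\le2,\ |h|\le\frac1{200}\}$. Cover $\Sigma$ by finitely many small balls centered in $\Sigma$, such that those centered in $\Gamma$ have their closures in $\Gamma$. We split $S\Psi_L$ into pieces using the dilate of a subordinate smooth partition of unity. Call an index $i$ \emph{high} on a piece if $|\xi_i|\ge2^{-11}L$ there. A high factor may be replaced by $\sum u_{L'}$, where $2^{-12}L\le L'\le4L$. For each such $L'$, any other factor may be replaced by $u_{\le KL'}$. Note that $L'\ge c$.

At each point of $\Sigma$ at least two coordinates have size $\ge\frac1{15}$, so every piece has two high indices. Placing these factors in $L^2$ and the others in $L^\infty$ gives (a). In (b) and (c) we use (a) at the times when $\|u(t)\|_{L^\infty}>A$, so consider the remaining times. By the Cauchy--Schwarz inequality, the product of any translates of $u_{L'}$, $u_{\le KL'}$, $u_{\le KL'}$ has $L^2_{t,x}$ norm at most $X_{L'}^{1/2}$. For (c) we form two such products and place the last two factors in $L^\infty$.

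For (b), we claim that each piece is a finite sum of symbols
\begin{equation}\label{factor}
L^{-1}(\xi_i-\xi_j)\widetilde S,\qquad\|\widetilde S\|_{\cM}\les\lambda(L),
\end{equation}
where $i$ and $j$ have opposite parity, $i$ is high, and a third index is also high. Pieces inside $\Gamma$ vanish except for boundedly many $L$, and on them all indices are high. Taylor's formula at the diagonal gives $S=\sum_{i=1}^5(\xi_i-\xi_{i+1})S_i$ in $\Gamma$ with smooth $S_i$, which proves the claim for these pieces.

Now let the center $\xi$ of a ball lie outside $\Gamma$, so that $\max|\xi_i-\xi_j|\ge\frac1{20}$. There are $i,j$ of opposite parity with $|\xi_i|\ge\frac14$ and $|\xi_i-\xi_j|\ge\frac1{100}$. Indeed, otherwise the coordinates of parity opposite to the largest one would be within $\frac1{100}$ of it, and the rest within $\frac2{100}$, which is impossible. As $|h|\le\frac1{200}$, one of the other four coordinates has size at least $\frac1{800}$. Dividing the piece by $(\xi_i-\xi_j)/L$ gives \eqref{factor}.

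The form with symbol \eqref{factor} is, up to conjugations and translations of the factors, a superposition of the functions
$$
L^{-1}\,\partial_x\big(u_{L'}\overline{u_{\le KL'}}\big)\cdot\big(u_{L''}u_{\le KL''}u_{\le KL''}\big)\cdot u,\qquad L',L''\approx L.
$$
On the times under consideration, each has $L^1_{t,x}$ norm $\les L^{-\sigma/2}X_{L'}^{1/2}X_{L''}^{1/2}A$. Summing in $L$ gives (b). None of these bounds is affected by translations of the factors.
\end{proof}

The next lemma is the normal form transform, in the density-flux form of \cite{it1,it4}. Some care is needed because $a$ is not smooth at the origin.

\begin{lemma}\label{lem:nf}
Let $\theta\in C_c^\infty(\R)$ be real and constant on $[-\frac12,\frac12]$. Let $n(\xi)$ be one of $1$, $\xi$, $a(\xi)$, and put
$$
m=\theta^2n,\qquad d(\xi_1,\xi_2)=\tfrac12\theta(\xi_1)\theta(\xi_2)\big(n(\xi_1)+n(\xi_2)\big).
$$
There are symbols $b,r$ on $\R^4$ such that
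\begin{equation}\label{nf}
\partial_t\big(\Lambda_2(d)+\Lambda_4(b)\big)+\partial_x\big(\Lambda_2(a[\xi_1,\xi_2]d)+\Lambda_4(r)\big)=-i\Lambda_6(b^+),
\end{equation}
and which have the following properties.
\begin{itemize}
\item[(i)] $b\in\cM$. For $|\xi|\le\frac16$ we have $b=b_0$, where $b_0=\frac12\theta(0)^2$ if $n=a$, and $b_0=0$ otherwise. If $\theta(0)=0$, then also $r=0$ for $|\xi|\le\frac16$.
\item[(ii)] $\|\chi(h/\delta)\,r\prod_j\chi(\xi_j/L)\|_{\cM}\les\lambda(L)$ for $L\ge1$.
\item[(iii)] $b$ and $r$ are smooth in $\Gamma$, and $r-a'(\xi)b=\frac12m'(\xi)$ at $(\xi,\xi,\xi,\xi)$, $\xi\neq0$.
\item[(iv)] $\chi(h/\delta)b^+$ is null.
\end{itemize}
\end{lemma}
\begin{proof}
Let $\xi_*=\xi_1-\xi_2+\xi_3=\xi_4+h$. For $(\xi_1,\xi_2,\xi_3)\ne0$ put
$$
f^{[2]}=\int_0^1\!\!\int_0^1f''\big(\xi_2+\tau(\xi_1-\xi_2)+\tau'(\xi_3-\xi_2)\big)\,d\tau d\tau'.
$$
Then $\Delta f:=f(\xi_1)-f(\xi_2)+f(\xi_3)-f(\xi_*)=-(\xi_1-\xi_2)(\xi_3-\xi_2)f^{[2]}$, and $a^{[2]}>0$. Define
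$$
b=\frac{m^{[2]}}{2a^{[2]}},\qquad r=q+a[\xi_*,\xi_4]\,b,
$$
$$
q=\int_0^1\big(\partial_1d(\xi_4+\tau h,\xi_4)+\partial_2d(\xi_1,\xi_1-\tau h)\big)\,d\tau-\tfrac12m[\xi_*,\xi_4].
$$
We have $d^+=d(\xi_4+h,\xi_4)-d(\xi_1,\xi_1-h)$. Inside $\Lambda_4$ we may replace $m(\xi_4)-m(\xi_1)$ by its symmetrization $-\frac12(\Delta m+h\,m[\xi_*,\xi_4])$. Hence $\Lambda_4(d^+)=\Lambda_4(-\frac12\Delta m+hq)$, and \eqref{dt} gives
\begin{align*}
\partial_t\Lambda_2(d)&=-\partial_x\Lambda_2(a[\xi_1,\xi_2]d)+\tfrac i2\Lambda_4(\Delta m)-\partial_x\Lambda_4(q),\\
\partial_t\Lambda_4(b)&=-i\Lambda_4(b\,\Delta a)-\partial_x\Lambda_4(a[\xi_*,\xi_4]b)-i\Lambda_6(b^+).
\end{align*}
Since $b\,\Delta a=\frac12\Delta m$, this proves \eqref{nf}.

The statements in (i) about $|\xi|\le\frac16$ follow from the definitions. For $f=a$ or $f=m$, the function $f^{[2]}$ is smooth where $\xi_1,\xi_2,\xi_3,\xi_*$ are all positive or all negative. Where $\xi_1\ne\xi_2$ we have
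\begin{equation}\label{f2}
f^{[2]}=\frac1{\xi_1-\xi_2}\int_0^1\big(f'(\xi_1+\tau(\xi_3-\xi_2))-f'(\xi_2+\tau(\xi_3-\xi_2))\big)\,d\tau,
\end{equation}
and there is a symmetric formula where $\xi_3\ne\xi_2$. Therefore $f^{[2]}$ is locally in $\cM$ on $\R^3\setminus\{0\}$. By Wiener's lemma and homogeneity, $\|\Psi_L/a^{[2]}\|_{\cM(\R^3)}\les L^{2-\sigma}$. For large $L$, the function $m^{[2]}\Psi_L$ vanishes in $\Gamma$, and outside $\Gamma$ one of $|\xi_1-\xi_2|$, $|\xi_3-\xi_2|$ is $\ges L$. Since $m'\in\cM$, formula \eqref{f2} and a partition of unity give $\|m^{[2]}\Psi_L\|_{\cM(\R^3)}\les L^{-1}$. Thus
\begin{equation}\label{bshell}
\|b\Psi_L\|_{\cM(\R^3)}\les L^{1-\sigma},\qquad L\ge1.
\end{equation}
This is summable and $b$ is constant near the origin, so $b\in\cM$.

For (ii), note that $q\in\cM$, because $\nabla d$ and $m'$ are. If $|h|\le2\delta$ and $\xi_1,\xi_2,\xi_3$ are $O(L')$ with $L'\ge1$, then $a[\xi_*,\xi_4]$ agrees with a symbol of norm $O(L'^{\,\sigma-1})$. By \eqref{bshell}, each dyadic piece of $b$ contributes $O(1)$, and $O(\lambda(L))$ pieces are involved.

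If $\xi\in\Gamma$, then all points at which $a$, $m$, $d$ or their derivatives are evaluated in $b$, $r$, $b^+$ have the sign of $\xi_1$ and size comparable to $|\xi|$. This gives the smoothness in (iii) and (iv), and shows that $b^+=0$ in $\Gamma$ for large $|\xi|$. On the diagonal $q=\frac12m'$, while $b^+$ is an alternating sum of four equal numbers. Finally, $b^+\in\cM$, and $b^+=0$ for $|\xi|\le\frac1{18}$ by (i).
\end{proof}

We always apply $\Pi=\chi(D/\delta)$ to \eqref{nf}. This multiplies each symbol by $\chi(h/\delta)$, and has no effect when we integrate against a weight with spectrum in $[-\delta,\delta]$. Lemmas~\ref{lem:multi} and \ref{lem:nf} give
\begin{equation}\label{nfbounds}
\begin{gathered}
\|\Pi\Lambda_4(b-b_0)\|_{L^1_x}\les U^2\bM_1,\qquad \|\Pi\Lambda_4(b)\|_{L^1_x}\les U^2M,\\
\|\Pi\Lambda_4(r)\|_{L^1_x}\les U^2(M+\bM_1),\qquad\|\Pi\Lambda_6(b^+)\|_{L^1(J\times\R)}\les\mathcal R(A).
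\end{gathered}
\end{equation}
The quadratic density and flux are $O(M)$ in $L^1_x$. Note that $\mathcal R(U)=U\bX_1$.

\begin{prop}\label{prop:dyadic}
Let $\eps_N=UN^{-\sigma/2}$. For all $N$ and all $A>0$,
\begin{equation}\label{massN}
\sup_{t\in J}\Big|\|u_N(t)\|_{L^2}^2-\|u_N(0)\|_{L^2}^2\Big|\les\eps_N^2\bM_N+\eps_NN^{-\sigma}\bX_N,
\end{equation}
\begin{equation}\label{XN}
X_N\les NM(1+\eps_N)^4\bM_N+(1+MN^{1-\sigma})(1+\eps_N)^2\big(AN^{-\sigma/2}\bX_N+B(A)U^4\bM_N\big).
\end{equation}
The constants depend only on $\sigma$.
\end{prop}
\begin{proof}
By \eqref{scaling} we may take $N=1$. To obtain \eqref{massN}, integrate \eqref{nf} with $\theta=\psi$, $n=1$, and use \eqref{nfbounds}.

For \eqref{XN}, let $\theta_1=\chi(\cdot/K)$, $w=\psi(D)u$ and $v=\theta_1(D)u$. Denote by $(\rho_w,j_w)$ and $(p_w,T_w)$ the density and the flux in \eqref{nf}, with $\Pi$ applied, for $\theta=\psi$ and $n=1$, $n=\xi$ respectively. Define $(\rho_v,j_v)$ and $(p_v,T_v)$ in the same way with $\theta=\theta_1$. For $z_0\in\R$ and a constant $R\ge1/\delta$ to be fixed, let
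$$
I(t)=\iint\Phi_R(x-y-z_0)\big(p_w(x)\rho_v(y)-\rho_w(x)p_v(y)\big)\,dxdy.
$$
By \eqref{nfbounds}, $|I|\les M(1+U)^4\bM_1$. The right side of \eqref{nf} contributes to $I'$ a term of $L^1(J)$ norm $\les M(1+U^2)\mathcal R(A)$. The rest of $I'$ is
$$
\iint\varphi_R(x-y-z_0)\big(T_w(x)\rho_v(y)-p_w(x)j_v(y)-j_w(x)p_v(y)+\rho_w(x)T_v(y)\big)\,dxdy,
$$
which we split as $I_4+I_6+I_8$ according to the degree in $u$. For fixed $x-y$, each term is the integral of a multilinear form in translates of $u$, and $\varphi_R$ is integrable. The symbols in $I_8$ are admissible by Lemma~\ref{lem:nf}(i),(ii). Hence $\|I_8\|_{L^1(J)}\les(U+U^2)\mathcal R(A)$.

Consider the part of $I_6$ that is quartic at $x$ and quadratic at $y$. By Lemma~\ref{lem:nf}(iii), the value of its symbol on the diagonal is
$$
\theta_1^2\Big(\tfrac12(\xi\psi^2)'-\tfrac12\xi(\psi^2)'\Big)=\tfrac12\psi^2 .
$$
The part that is quadratic at $x$ and quartic at $y$ has the diagonal value
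$$
\psi^2\Big(\tfrac12(\xi\theta_1^2)'-\tfrac12\xi(\theta_1^2)'\Big)=\tfrac12\psi^2 .
$$
These are also the diagonal values for $\frac12\Pi(|wv|^2)(x)\,\Pi(|v|^2)(y)$ and $\frac12\Pi(|w|^2)(x)\,\Pi(|v|^4)(y)$. All four symbols are admissible and smooth in $\Gamma$. They vanish in $\Gamma$ for large $|\xi|$, since each of their terms has a compactly supported factor. So the two differences are null, and Lemma~\ref{lem:multi}(b) gives
$$
I_6=\frac12\iint\varphi_R(x-y-z_0)\big(|wv|^2(x)|v|^2(y)+|w|^2(x)|v|^4(y)\big)\,dxdy+O_{L^1(J)}(\mathcal R(A)).
$$

It remains to treat $I_4$. Put $F(z,y)=w(y+z+z_0)\overline{v(y)}$. The quartic part of $I$ equals $\la\Phi_R(z)D_yF,F\ra$, and $I_4$ is its derivative along the linear flow, under which $iF_t=(a(D_z)-a(D_z-D_y))F$. Let $F_g(z)$ be the Fourier transform of $F$ in $y$. It vanishes unless $|g|\le2K+2$, and
$$
I_4=\frac1{2\pi}\int g^2\big\la i[f_g(D),\Phi_R]F_g,F_g\big\ra\,dg,\qquad f_g(\xi)=\frac{a(\xi)-a(\xi-g)}g.
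$$
On the Fourier side the commutator has the kernel $\frac1{2\pi}\widehat{\varphi_R}(\xi-\xi')f_g[\xi,\xi']$, and $F_g$ has spectrum in $\operatorname{supp}\psi$. Hence only the values of $f_g'$ on $\{\frac14\le|\xi|\le4\}$ matter. We may thus replace $f_g'$ by $1+\omega(f_g'-1)$, where $0\le\omega\le1$ is smooth, equal to $1$ on this set, and supported in $\{\frac18\le|\xi|\le8\}$.

The new function satisfies the hypotheses of Lemma~\ref{lem:comm} uniformly in $|g|\le2K+2$. The lower bound follows from $f_g'=\int_0^1a''(\xi-\tau g)\,d\tau$. The same formula gives uniform smoothness for $|g|\le\frac1{16}$, and for $|g|\ge\frac1{16}$ we use the kernel bound for $a'$ from Section 2. Fixing $R$ large, we obtain
$$
I_4\ges\int\varphi_R(z)\big\|\partial_y\big(w(\cdot+z+z_0)\bar v\big)\big\|_{L^2}^2dz.
$$

Integrating $\operatorname{Re}I'$ over $J$, we find that
$$
\int_J\int\varphi_R(z)\Big(\big\|w(\cdot+z+z_0)v^2\big\|_{L^2}^2+\big\|\partial_y\big(w(\cdot+z+z_0)\bar v\big)\big\|_{L^2}^2\Big)\,dzdt
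$$
is bounded by the right side of \eqref{XN}. Finally, $w$ is its own convolution with a fixed Schwartz function, which is $O(\varphi_R)$. By the Cauchy--Schwarz inequality the same bound holds with the average in $z$ replaced by the value at $z=0$. Since $z_0$ is arbitrary, \eqref{XN} follows.
\end{proof}

At high frequencies $\eps_N$ is small, and the proposition can be iterated. This bounds the Sobolev norm by an arbitrarily small power of
$$
X=2+\sum_{N\ge1}X_N.
$$

\begin{prop}\label{prop:high}
Let $s>\frac12$ and $\epsilon>0$. There is a number $Q$ with $2\le Q\le C_\epsilon X^\epsilon$ such that
\begin{equation}\label{H}
\sup_{t\in J}\|u(t)\|_{H^s}^2+U+\sum_{N\ge1}N^{2s}M_N+\sum_{N\ge Q}N^{2s-1}X_N\le Q.
\end{equation}
Here $C_\epsilon$ depends only on $\epsilon,\sigma,s$ and an upper bound for $\|u_0\|_{H^s}$.
\end{prop}
\begin{proof}
Let $k>2s$ be large. Constants may depend on $k$ and on $\|u_0\|_{H^s}$. For a small $\eps\in(0,1)$, let $N_1\ge1/c$ be the least dyadic number with $\eps_{N_1}\le\eps$. Put
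$$
N_*=N_1X^{1/k},\qquad\omega_N=N^{2s}\min(1,N/N_*)^{k-2s}.
$$
Then $\omega_{N_1}X=N_*^{2s}$. Since $2s>1$, we also have
\begin{equation}\label{schur}
\sum_{N\le L/c}\omega_N\,\lambda(L/N)(1+L/N)\les\omega_L.
\end{equation}
For $N\ge N_1$, Proposition~\ref{prop:dyadic} with $A=U$ gives
$$
M_N\les\|u_N(0)\|_{L^2}^2+\eps\big(\bM_N+N^{-1}\bX_N\big),\qquad N^{-1}X_N\les\bM_N+\eps N^{-1}\bX_N.
$$
Let $\mathfrak m=\sum_{N\ge N_1}\omega_NM_N$ and $\mathfrak x=\sum_{N\ge N_1}\omega_NN^{-1}X_N$, both of which are finite. We sum the last inequalities using \eqref{schur}. The frequencies $cN_1\le L<N_1$ contribute $O(\omega_{N_1}X)$, so
$$
\mathfrak m\les N_*^{2s}+\eps(\mathfrak m+\mathfrak x),\qquad\mathfrak x\les N_*^{2s}+\mathfrak m+\eps\mathfrak x,
$$
with constants independent of $\eps$. Fixing $\eps$ small, we get $\mathfrak m+\mathfrak x\les N_*^{2s}$. Together with mass conservation this yields
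$$
\sum_{N\ge1}N^{2s}M_N+\sum_{N\ge N_*}N^{2s-1}X_N\les N_*^{2s}.
$$
Hence $U\les N_*^{1/2}$ by the Gagliardo--Nirenberg inequality, and
$$
N_*\les(1+U)^{2/\sigma}X^{1/k}\les N_*^{1/\sigma}X^{1/k}.
$$
As $\sigma>1$, we conclude that $N_*\les X^{\sigma/(k(\sigma-1))}$. Take $k$ large, and let $Q$ be a large multiple of $N_*^{2s}$.
\end{proof}

\section{Decay of Large Solutions}

In this section $s>\frac12$, and $Q\ge2$ is any number for which \eqref{H} holds. All constants and exponents depend only on $\sigma$ and $s$.

\begin{prop}\label{prop:decay}
There is $C_1$ such that $B(A)\le(Q/A)^{C_1}$ for $0<A\le1$.
\end{prop}

Before the proof we establish two lemmas. With the notation of Lemma~\ref{lem:window}, define
$$
\mathcal K_x=\iint(\xi-\eta)\big(a'(\xi)-a'(\eta)\big)\,d\nu_x(\xi)d\nu_x(\eta),\qquad V_x=\int\zeta_x^2|u|^4dy,
$$
$$
G_\ell(t)=\frac1{\ell^2}\int\big(\mathcal K_x+\mu_xV_x\big)\,dx .
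$$
All three are nonnegative, since $a$ is convex. The first lemma is a Morawetz estimate with variable width.

\begin{lemma}\label{lem:mor}
If $\ell:J\to[1,\infty)$ is Lipschitz and $|\ell'|\le\ell^{(1-\sigma)/2}$, then
$$
\int_JG_{\ell(t)}(t)\,dt\les Q^2\Big(1+\int_J\ell(t)^{-\sigma}dt\Big).
$$
\end{lemma}
\begin{proof}
Let $\Theta$ be the odd primitive of $\zeta^2*\zeta^2$, and let
$$
I_\ell(t)=2\iint\Theta\Big(\frac{y-y'}\ell\Big)p(y)\rho(y')\,dydy'.
$$
The function $\Theta(\cdot/\ell)*\rho$ is $O(M)$ in $W^{1,\infty}$, so $|I_\ell|\les M\|u\|_{H^{1/2}}^2\le Q^2$. We have
\begin{equation}\label{conv}
\Theta'\Big(\frac{y-y'}\ell\Big)=\frac1\ell\int\zeta_x^2(y)\zeta_x^2(y')\,dx.
\end{equation}
Hence, by \eqref{laws},
$$
\partial_tI_\ell=\frac1{\ell^2}\int\Big(2\mu_x\int\zeta_x^2T-2P_x\int\zeta_x^2j+\mu_xV_x\Big)\,dx.
$$
Since $a'$ is H\"older continuous of order $\sigma-1$, Lemma~\ref{lem:window} gives
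$$
\int\zeta_x^2T=\int\xi a'\,d\nu_x+O(Q\ell^{1-\sigma}),\qquad\int\zeta_x^2j=\int a'\,d\nu_x+O(Q\ell^{1-\sigma}),
$$
and $\int(\mu_x+|P_x|)\,dx\les\ell Q$. As $\mathcal K_x=2\mu_x\int\xi a'\,d\nu_x-2P_x\int a'\,d\nu_x$, we obtain
\begin{equation}\label{It}
\partial_tI_\ell=G_\ell+O(Q^2\ell^{-\sigma}).
\end{equation}

To differentiate in $\ell$, let $f_x=\zeta_xu$ and $g_x(y)=\frac{y-x}\ell f_x(y)$. Using \eqref{conv} and $y-y'=(y-x)-(y'-x)$, we find
\begin{align*}
\partial_\ell I_\ell&=-\frac2{\ell^2}\int\big(\mu_x\operatorname{Re}\la Df_x,g_x\ra-P_x\la f_x,g_x\ra\big)\,dx\\
&=-\frac1{\pi\ell^2}\operatorname{Re}\iiint(\xi-\eta)\,\widehat{f_x}(\xi)\overline{\widehat{g_x}(\xi)}\,d\xi\,d\nu_x(\eta)\,dx.
\end{align*}
Because $a''\ges(|\xi|+|\eta|)^{\sigma-2}$ between $\xi$ and $\eta$,
$$
(\xi-\eta)^2\les(\xi-\eta)\big(a'(\xi)-a'(\eta)\big)\la\xi\ra\la\eta\ra .
$$
The Cauchy--Schwarz inequality and Lemma~\ref{lem:window}, whose first bound also applies to $g_x$, now give
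$$
|\partial_\ell I_\ell|\les\frac1{\ell^2}\int\mathcal K_x^{1/2}\|g_x\|_{H^{1/2}}\|f_x\|_{H^{1/2}}\,dx\les Q\,\ell^{-1/2}G_\ell^{1/2}.
$$
Thus $|\ell'\partial_\ell I_\ell|\le\frac12G_\ell+CQ^2\ell^{-\sigma}$. With \eqref{It} this gives $\frac d{dt}I_{\ell(t)}\ge\frac12G_\ell-CQ^2\ell^{-\sigma}$, and we integrate over $J$.
\end{proof}

The second lemma shows that a concentration is seen by $G_\ell$ for a time proportional to $\ell$. The idea is that the energy of a window, measured relative to its mean frequency, is nearly conserved. We truncate the energy at a high frequency, since \eqref{H} need not control its flux.

\begin{lemma}\label{lem:persist}
There is $C_2$ with the following property. Let $0<A\le1$ and $W=(Q/A)^{C_2}$. If $t_0,t_1\in J$, $\|u(t_0)\|_{L^\infty}>A$, $\ell\ge W$ and $|t_1-t_0|\le\ell/W$, then $G_\ell(t_1)\ge(W\ell)^{-1}$.
\end{lemma}
\begin{proof}
Let $Z=Q/A\ge2$. Any constant can be absorbed in a power of $Z$. By \eqref{H} and the Sobolev embedding, $u(t_0)$ is H\"older continuous with norm $O(Q)$. So $|u(t_0)|\ge A/2$ on an interval of length $Z^{-C}\le\frac12$. For every $x$ within distance $\ell/2$ of its center,
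\begin{equation}\label{eta}
\mu_x(t_0)\ge\eta,\qquad V_x(t_0)\ge\eta,
\end{equation}
where $\eta$ is a fixed negative power of $Z$. Fix such an $x$.

Let $N\ge Q/c$ be dyadic. It will be of the size of a large power of $Z$, chosen before $W$. Let $\theta=\chi(\cdot/N)$, and define
$$
e_n(t)=\int\zeta_x^2\operatorname{Re}\big(\overline{u_{\le N}}\,n(D)u_{\le N}\big)\,dy
$$
for $n=1$ and $n=\xi$. For $n=a$ we use the same expression plus $\frac12V_x$. Rescale $N$ to $1$, and integrate \eqref{nf}, with the cutoff $\chi$, against the rescaled weight $\zeta_x^2$. This weight has spectrum in $[-\delta,\delta]$ and derivative $O(1/(N\ell))$. The term $\frac12V_x$ is exactly the contribution of $\Lambda_4(b_0)$. By \eqref{nfbounds} with $A=U$ and \eqref{scaling}, in all three cases
$$
|e_n(t_1)-e_n(t_0)|\les U^2\bM_N+UN^{-\sigma/2}\bX_N+\frac{|t_1-t_0|}\ell N^{\sigma-1}\big(N^\sigma M+U^2(M+\bM_N)\big).
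$$
From \eqref{H} we have $\bM_N\les Q/N$ and $\bX_N\les Q$. Therefore
\begin{equation}\label{en}
|e_n(t_1)-e_n(t_0)|\les\mathcal E:=Q^3\big(N^{-1/2}+N^3W^{-1}\big).
\end{equation}
Let $\Xi=Q/\eta$. We choose $N$, and then $C_2$, so large that $\Xi^2\mathcal E$ is a sufficiently small multiple of $\eta$ and $W\ge4\eta^{-2}$.

Since $|e_1-\mu_x|\les QN^{-1/2}$, it follows from \eqref{eta} and \eqref{en} that $\mu_x(t_1)\ge\eta/2$. Hence the mean frequency $\xi_0=P_x(t_1)/\mu_x(t_1)$ is $O(\Xi)$. Put
$$
a_0(\xi)=a(\xi)-a(\xi_0)-a'(\xi_0)(\xi-\xi_0)=a(\xi)+c_1\xi+c_0 .
$$
Then $a_0\ge0$ and $|c_0|+|c_1|\les\Xi^2$. The symbol $\frac12\theta(\xi_1)\theta(\xi_2)(a_0(\xi_1)+a_0(\xi_2))$ has Lipschitz constant $O(\Xi^2N^2)$. By Lemma~\ref{lem:window}, at both times,
$$
e_a+c_1e_\xi+c_0e_1=\int\theta^2a_0\,d\nu_x+\tfrac12V_x+O(\Xi^2\mathcal E).
$$
At time $t_0$ the main terms on the right add up to at least $\eta/2$. Using \eqref{en} and $\theta^2\le1$, we conclude that
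$$
\int a_0\,d\nu_x+\tfrac12V_x\ge\frac\eta4\qquad\text{at time }t_1.
$$
At this time $\int(\xi-\xi_0)\,d\nu_x=0$. So, by the convexity of $a$,
$$
\mathcal K_x=2\mu_x\int(\xi-\xi_0)\big(a'(\xi)-a'(\xi_0)\big)\,d\nu_x\ge2\mu_x\int a_0\,d\nu_x .
$$
Thus $\mathcal K_x+\mu_xV_x\ge\eta^2/4$ at time $t_1$, for all $x$ in an interval of length $\ell$. This proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:decay}]
Let $W$ be as in Lemma~\ref{lem:persist}, let $\ell_0\ge W$, and put $\tau=\ell_0/W$. Choose a maximal $\tau$-separated subset $\{t_1,\dots,t_n\}$ of $\{t\in J:\|u(t)\|_{L^\infty}>A\}$. Then $B(A)\le2n\tau$. We may assume $n\ge2$, so that $|J|\ge\tau$. Define
$$
\ell(t)=\Big(\ell_0^{(\sigma+1)/2}+\min_i|t-t_i|\Big)^{2/(\sigma+1)}.
$$
Then $|\ell'|\le\ell^{(1-\sigma)/2}$ almost everywhere, and
$$
\int_J\ell(t)^{-\sigma}dt\les n\int_{\ell_0}^\infty\ell^{-\sigma}\ell^{(\sigma-1)/2}\,d\ell\les n\,\ell_0^{(1-\sigma)/2}.
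$$
The intervals $J\cap(t_i-\frac\tau2,t_i+\frac\tau2)$ are disjoint and have length at least $\tau/2$. On each of them $\ell_0\le\ell(t)\le2\ell_0$. Lemma~\ref{lem:persist}, applied at each $t$ with the width $\ell(t)$, gives $G_{\ell(t)}(t)\ge(2W\ell_0)^{-1}$ there. By Lemma~\ref{lem:mor},
$$
\frac n{4W^2}\les Q^2+nQ^2\ell_0^{(1-\sigma)/2}.
$$
Take $\ell_0=(CQW)^{4/(\sigma-1)}$ with $C$ large, so that the last term is absorbed on the left. Then $n\les Q^2W^2$. Both $n$ and $\tau$ are now bounded by powers of $Q/A$.
\end{proof}

\section{Uniform Bounds on the Real Line}

We can now close the estimates and prove the theorems.

\begin{proof}[Proof of Theorem~\ref{thm:1}]
First let $u_0\in H^\infty$, and let $Q\ge2$ satisfy \eqref{H}. For dyadic $N\le1$ put
$$
Y(N)=2+\sum_{L\ge N}\lambda(L)X_L .
$$
The terms with $L\ge Q$ add up to $O(Q)$. For $N\le L<Q$ we use \eqref{XN} and Proposition~\ref{prop:decay}. In this range $M$, $U$, $\eps_L$ and $\bM_L$ are bounded by powers of $Q/N$, and $\bX_L\les\lambda(1/N)Y(cN)$. Hence there is $C_3=C_3(\sigma,s)$ such that
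$$
Y(N)\les(Q/N)^{C_3}\big(A\,Y(cN)+A^{-C_3}\big),\qquad0<A\le1.
$$
Choosing $A=Y(cN)^{-1/(C_3+1)}$ gives
$$
Y(N)\les(Q/N)^{C_3}\,Y(cN)^\vartheta,\qquad\vartheta=\frac{C_3}{C_3+1}<1.
$$
Let $\kappa=C_3(C_3+1)$, so that $\kappa-C_3=\kappa\vartheta$. The number $Y_*=\sup_{N\le1}N^\kappa Y(N)$ is finite, because $J$ is compact and $u$ is smooth. Multiplying by $N^\kappa$ we get $Y_*\les Q^{C_3}Y_*^\vartheta$. Therefore
$$
X\le Y(1)\le Y_*\les Q^\kappa .
$$
The exponent $\kappa$ depends only on $\sigma$ and $s$. We may thus take for $Q$ the number given by Proposition~\ref{prop:high} with $\epsilon=1/(2\kappa)$. Then $X\les X^{1/2}$, so $X$, $Q$ and $Y_*$ are bounded in terms of $\sigma$, $s$ and $\|u_0\|_{H^s}$. As $J$ is arbitrary, we have proved that with $J=\R$
\begin{equation}\label{final}
\sup_t\|u(t)\|_{H^s}^2+\sum_{N\ge1}\big(N^{2s}M_N+N^{2s-1}X_N\big)+\sup_{N\le1}N^\kappa X_N+\sup_{A\le1}A^{C_1}B(A)\le C.
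\end{equation}

For general $u_0\in H^s$, apply this to the data $\chi(D/N)u_0$. The corresponding solutions are uniformly bounded in $H^s$, which is an algebra. By Gronwall's inequality they converge in $C(J;H^s)$, for every compact $J$, to a solution with data $u_0$. The same inequality gives uniqueness. The bound \eqref{final} passes to the limit by Fatou's lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:2}]
The function $\|u(t)\|_{L^\infty}$ is bounded, and by \eqref{final} it lies in $L^p(\R)$ for $p>C_1$. It is also uniformly continuous, since $u$ is bounded in $H^s$ and $u_t$ is bounded in $H^{s-\sigma}$. Hence it tends to zero.

Next, $u_L=\psi(D/L)u_{\le KL}$. Applying H\"older's inequality to this convolution in four of the six factors, we get $\|u_L\|_{L^6(\R\times\R)}^6\les X_L$. By \eqref{final}, $\sum_{L>N}X_L^{1/6}\le C_N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:3}]
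For smooth solutions, \eqref{massN} bounds the sum in the theorem by a constant times
$$
\sum_{N\ge1}\big(N^{2s+\frac\sigma2-1}\bM_N+N^{2s-1}\bX_N\big)\les\sum_{L\ge c}\big(L^{2s}M_L+L^{2s-1}X_L\big),
$$
which is controlled by \eqref{final}. The general case follows by approximation.

Let $\theta\in C_c^\infty$ be real and constant near the origin. After a dyadic rescaling, Lemma~\ref{lem:nf} applies to $\theta$ with $n=1$. By \eqref{nfbounds} and \eqref{final}, the function
$$
t\mapsto\|\theta(D)u(t)\|_{L^2}^2+\int\Lambda_4(b)\,dx
$$
has bounded variation on $\R$, and this property also survives the approximation. The second term is $O(M\|u(t)\|_{L^\infty}^2)$, so it tends to zero. Thus $\int\theta^2|\widehat u(t)|^2d\xi$ has limits as $t\to\pm\infty$. The functions $\theta^2$ span a dense subspace of $C_0(\R)$, which gives the measures $\nu_\pm$.

The bound on $\sum N^{2s}M_N$ shows that $\int_{|\xi|>R}\la\xi\ra^{2s}|\widehat u(t)|^2d\xi\to0$ as $R\to\infty$, uniformly in $t$. We may therefore test against any continuous function which is $O(\la\xi\ra^{2s})$. The last statement follows from the conservation of energy and $\|u(t)\|_{L^4}\to0$.
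\end{proof}

\begin{thebibliography}{99}
\bibitem{bptv} D. Berti, F. Planchon, N. Tzvetkov, N. Visciglia, \emph{New bounds on the high Sobolev norms of the 1d NLS solutions}, arXiv:2407.17993.
\bibitem{bou} J. Bourgain, \emph{On the growth in time of higher Sobolev norms of smooth solutions of Hamiltonian PDE}, Int. Math. Res. Not. (1996).
\bibitem{chkl} Y. Cho, G. Hwang, S. Kwon, S. Lee, \emph{Well-posedness and ill-posedness for the cubic fractional Schr\"odinger equations}, Discrete Contin. Dyn. Syst. 35 (2015).
\bibitem{cgt} J. Colliander, M. Grillakis, N. Tzirakis, \emph{Tensor products and correlation estimates with applications to nonlinear Schr\"odinger equations}, Comm. Pure Appl. Math. 62 (2009).
\bibitem{ckstt2} J. Colliander, M. Keel, G. Staffilani, H. Takaoka, T. Tao, \emph{Sharp global well-posedness for KdV and modified KdV on $\R$ and $\mathbb T$}, J. Amer. Math. Soc. 16 (2003).
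\bibitem{ckstt} J. Colliander, M. Keel, G. Staffilani, H. Takaoka, T. Tao, \emph{Global existence and scattering for rough solutions of a nonlinear Schr\"odinger equation on $\R^3$}, Comm. Pure Appl. Math. 57 (2004).
\bibitem{det} S. Demirbas, M. B. Erdo\u{g}an, N. Tzirakis, \emph{Existence and uniqueness theory for the fractional Schr\"odinger equation on the torus}, Adv. Lect. Math. 34, International Press, 2016.
\bibitem{dod} B. Dodson, \emph{Global well-posedness and scattering for the mass critical nonlinear Schr\"odinger equation with mass below the mass of the ground state}, Adv. Math. 285 (2015).
\bibitem{dm} B. Dodson, J. Murphy, \emph{A new proof of scattering below the ground state for the non-radial focusing NLS}, arXiv:1712.09962.
\bibitem{egt} M. B. Erdo\u{g}an, T. B. G\"urel, N. Tzirakis, \emph{Smoothing for the fractional Schr\"odinger equation on the torus and the real line}, Indiana Univ. Math. J. 68 (2019).
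\bibitem{it1} M. Ifrim, D. Tataru, \emph{Global solutions for 1D cubic defocusing dispersive equations: Part I}, arXiv:2205.12212.
\bibitem{it4} M. Ifrim, D. Tataru, \emph{Global solutions for 1D cubic defocusing dispersive equations, Part IV: general dispersion relations}, arXiv:2410.10052.
\bibitem{ip} A. D. Ionescu, F. Pusateri, \emph{Nonlinear fractional Schr\"odinger equations in one dimension}, arXiv:1209.4943.
\bibitem{krs} A. Kapetanios, J. L. Rodrigo, V. Sohinger, \emph{Bounds on the growth of high Sobolev norms of solutions to the fractional nonlinear Schr\"odinger equation on $\R^2$ and $\R^3$}, arXiv:2606.14384.
\bibitem{kvz} R. Killip, M. Vi\c{s}an, X. Zhang, \emph{Low regularity conservation laws for integrable PDE}, Geom. Funct. Anal. 28 (2018).
\bibitem{kls} K. Kirkpatrick, E. Lenzmann, G. Staffilani, \emph{On the continuum limit for discrete NLS with long-range lattice interactions}, Comm. Math. Phys. 317 (2013).
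\bibitem{kt} H. Koch, D. Tataru, \emph{Conserved energies for the cubic nonlinear Schr\"odinger equation in one dimension}, Duke Math. J. 167 (2018).
\bibitem{laskin} N. Laskin, \emph{Fractional quantum mechanics and L\'evy path integrals}, Phys. Lett. A 268 (2000).
\bibitem{ms} A. Megretski, N. Skouloudis, \emph{Global well-posedness for the periodic fractional cubic NLS in 1D}, arXiv:2508.01204.
\bibitem{nak} K. Nakanishi, \emph{Energy scattering for nonlinear Klein--Gordon and Schr\"odinger equations in spatial dimensions 1 and 2}, J. Funct. Anal. 169 (1999).
\bibitem{pv} F. Planchon, L. Vega, \emph{Bilinear virial identities and applications}, Ann. Sci. \'Ec. Norm. Sup\'er. 42 (2009).
\bibitem{sw} J.-C. Saut, Y. Wang, \emph{Global dynamics of small solutions to the modified fractional Korteweg--de Vries and nonlinear Schr\"odinger equations}, arXiv:2011.02035.
\bibitem{soh} V. Sohinger, \emph{Bounds on the growth of high Sobolev norms of solutions to nonlinear Schr\"odinger equations on $\R$}, arXiv:1003.5707.
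\bibitem{thi} J. Thirouin, \emph{On the growth of Sobolev norms of solutions of the fractional defocusing NLS equation on the circle}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 34 (2017).
\bibitem{wang} J. Wang, \emph{Global well-posedness of cubic fractional Schr\"odinger equation with rough data}, arXiv:2606.11376.
\end{thebibliography}

\end{document}
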